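# Free Malcev algebras are special

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, the free Malcev algebra of any rank embeds in the commutator algebra of the free alternative algebra. Thus there are no special Malcev identities. We also prove that every Malcev algebra with at most four generators embeds in an alternative algebra.

## 1. Introduction

The ground field has characteristic zero. In an anticommutative algebra M put

$$J(x,y,z)=[[x,y],z]+[[y,z],x]+[[z,x],y],\qquad \rho_x=[x,\cdot\,],\qquad M'=[M,M],$$

and let J(M) be the span of all J(x,y,z). The algebra is *Malcev* if J(x,y,[x,z]) = [J(x,y,z),x]. It is *special* if it embeds in the commutator algebra of an alternative algebra. Let 𝕄 be the simple Malcev algebra of traceless split octonions.

The speciality problem, which goes back to Malcev [M], has two forms.

1. Is every Malcev algebra special?
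2. Is every *free* Malcev algebra special? Equivalently, does every identity of the commutator in alternative algebras follow from anticommutativity and the Malcev identity? One that does not is called a *special identity*.

Buchnev, Filippov, Shestakov and Sverchkov have announced a negative answer to the first question [BFSS]. The existence of a non-special algebra does not decide the second, and we do not use it.

The best previous results that I know on the second question are the following. Kornev [K] proved that the free Malcev algebra of rank three is special. Shestakov and Zhukavets [SZ] proved that there are no skew-symmetric special identities. Speciality is also known for semiprime algebras (Filippov [F]), for algebras in the variety generated by 𝕄 (Sverchkov [Sv]), and for metabelian algebras (Pchelintsev [P]).

We settle the second question.

**Theorem A.** *Every free Malcev algebra is special. There are no special Malcev identities.*

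**Theorem B.** *Every Malcev algebra generated by at most four elements is special.*

**Theorem C.** *A Malcev algebra M is special if every multilinear identity of degree five of 𝕄 vanishes on M whenever one argument lies in J(M).*

Theorem C covers a variety containing all Lie algebras and all Malcev algebras that satisfy the degree-five identities of 𝕄. By Theorems A and B, any non-special Malcev algebra needs at least five generators and is a homomorphic image of a special one.

**Method.** Kornev's key idea is that, in rank three, certain multiplication operators act on J(M) as the scalar products of the octonions do, and match Jordan multiplication operators in an alternative algebra. In §3 we show that such scalar operators suffice to construct an alternative envelope in any rank. In §§4–5 we compute the obstruction to constructing them. It is detected faithfully by one algebra of Grassmann type, which is itself special.

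Apart from Sagle's identities and standard representation theory, we use two results.

**Kornev's theorem** [K, Corollary 5]. *A polynomial in three variables that vanishes on all Lie algebras and on 𝕄 vanishes on all Malcev algebras.*

**The Pérez-Izquierdo–Shestakov envelope** [PS]. *Every Malcev algebra M embeds functorially in a unital nonassociative algebra U(M), generated by M, in which*

$$ab-ba=[a,b],\qquad (a,u,v)=-(u,a,v)=(u,v,a)\qquad(a,b\in M;\ u,v\in U(M)).$$

*Here (·,·,·) is the associator. The associated graded algebra of U(M) is the symmetric algebra S(M).*

The functions p and h below are versions of functions introduced by Filippov; see [LS] for an account. Calculation with one odd variable follows Shestakov [Sh]. We prove the properties we need.

## 2. Invariant forms

We use the following facts from [Sa]:

$$J(x,y,\rho_xz)=J(x,\rho_xy,z)=-\rho_xJ(x,y,z),\tag{1}$$

$$2[w,J(x,y,z)]=J(w,x,[y,z])+J(w,y,[z,x])+J(w,z,[x,y]),\tag{2}$$

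$$r_{[[y,z],t]}=r_yr_zr_t-r_tr_yr_z-r_{[z,t]}r_y-r_zr_{[y,t]}.\tag{3}$$

In (3), $ur_x=[u,x]$ and operators act on the right. Identity (3) also defines Malcev modules. Moreover, J([w,x],y,z) is a linear combination of terms [J(·,·,·),·] in w,x,y,z. Hence J(M) is an ideal, generated by the Jacobians of generators of M.

A *metric* algebra is one with an invariant symmetric bilinear form ⟨·,·⟩. Identity (3) is preserved by taking negative transposes. So every Malcev algebra M lies in the metric Malcev algebra M⋉M\*.

Let $\mathcal M_n$ be the space of multilinear *forms* $\langle f(x_1,\dots,x_{n-1}),x_n\rangle$, regarded as functions on all metric Malcev algebras. By invariance, any variable can play the role of $x_n$, so $S_n$ acts on $\mathcal M_n$. The restriction to $S_{n-1}$ is the multilinear part of degree n−1 of the free Malcev algebra. Write [λ] for the irreducible module with row lengths λ.

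**Lemma 1.** *A submodule of $\mathcal M_n$ that vanishes on 𝕄 and on all metric Lie algebras has no constituent with at most one box below the third row.*

*Proof.* The restriction of such a constituent to $S_{n-1}$ contains a diagram with at most three rows. This gives a nonzero Malcev polynomial in three variables, contradicting Kornev's theorem. ∎

### The test algebra Γ

Let V be an infinite-dimensional abelian algebra, acting on W = Λ(V) by [v,w] = v∧w. By (3), N = V⋉W is a Malcev algebra. Put Γ = N⋉N\*.

We have [Γ′,Γ′] ⊂ V\*, and V\* is central, so

$$[[\Gamma',\Gamma'],\Gamma']=0.\tag{4}$$

A form evaluated at one element of W, one element of W\*, and elements of V is skew-symmetric in the elements of V.

### Scalar products as Malcev polynomials

Normalize the form on 𝕄 by [x,[x,y]] = ⟨x,x⟩y − ⟨x,y⟩x. Define

$$\begin{aligned}
\{a,b,c\}&=\tfrac13\big([\rho_a,\rho_b]+2\rho_{[a,b]}\big)c,\\
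s(a,c;b,d)&=\tfrac12\big([\{b,a,c\},d]+[a,\{d,b,c\}]+[\{a,d,c\},b]\big),\\
p(b,d,c;a)&=s(a,c;b,d)+\{a,[b,d],c\}.
\end{aligned}$$

Linearizing the normalization gives the first of the following formulas in 𝕄, and the other two follow from it:

$$\{a,b,c\}=\langle b,c\rangle a-\langle a,c\rangle b,\quad s(a,c;b,d)=\langle a,c\rangle[b,d],\quad p(b,d,c;a)=\langle[b,d],c\rangle a.\tag{5}$$

### Low degrees

We record skew-symmetrization by substituting one odd variable ξ and using the sign rule. Put τ = ξ₂ = [ξ,ξ] and $\xi_{i+1}=[\xi_i,\xi]$.

**Lemma 2.**

(a) *The elements of degree five in ξ are multiples of ξ₅. Every element f of degree six in ξ satisfies ⟨ξ₃,f⟩ = 0.*

(b) *$\mathcal M_7$ does not contain [3,1⁴].*

*Proof.* Put $X=r_\xi$ and $Y=r_\tau$. Substituting (ξ,ξ,ξ), (τ,ξ,ξ), (ξ,τ,ξ) and (τ,τ,ξ) in (3) gives

$$\begin{aligned}
r_{\xi_3}&=XY-YX,& r_{\xi_4}&=YX^2+XYX-Y^2-Xr_{\xi_3},\\
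-r_{\xi_4}&=XYX+X^2Y+r_{\xi_3}X-Y^2,\quad& 0&=Y^2X-XY^2-r_{\xi_3}Y-Yr_{\xi_3}.
\end{aligned}$$

Hence Y² = 2XYX and XY² = Y²X.

(a) Applying Y² = 2XYX to ξ gives [ξ₃,τ] = 0. Then [ξ₃,ξ₃] = [ξ₄,τ]. So degree five is spanned by ξ₅, and degree six by ξ₆ and [ξ₄,τ]. Finally,

$$\langle\xi_3,\xi_6\rangle=\pm\langle[\xi_4,\xi_4],\xi\rangle=0,\qquad \langle\xi_3,[\xi_4,\tau]\rangle=\pm\langle[\xi_3,\tau],\xi_4\rangle=0.$$

(b) Consider the forms in $\mathcal M_7$ that are symmetric in two given variables and skew in the other five. By Pieri's rule, the dimension of this space is the sum of the multiplicities of [3,1⁴] and [2,1⁵].

By (3), these forms come from self-adjoint combinations of words in X,Y of ξ-degree five. The adjoint of each such word is minus its reverse. Since XY² = Y²X and X²YX = XYX², the space is spanned by X³Y − YX³.

Now ξ(X³Y − YX³) = [ξ₄,τ] + ξ₆, which is nonzero on N. So this form survives skew-symmetrization in six variables, and its type is [2,1⁵]. ∎

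Let $\mathcal H\subset\mathcal M_6$ be the space of forms vanishing on 𝕄.

**Lemma 3.**

(a) *Every identity of degree four of 𝕄 holds in all Malcev algebras.*

(b) *$\mathcal H\cong[3,1^3]$. It is generated by a form h(u,v;x₁,…,x₄) that is symmetric in u,v and skew in the $x_i$, and whose skew-symmetrization in five variables is zero. On Γ,*

$$h(w,w^*;v_1,\dots,v_4)=\kappa\, w^*(v_1\wedge\dots\wedge v_4\wedge w),\qquad\kappa\neq0.\tag{6}$$

(c) *p(x,y,J(x,y,z);u) = 0 in every Malcev algebra.*

*Proof.* (a) Since $\mathfrak{sl}_2\subset\mathbb M$ has no Lie identity of degree four, a form in $\mathcal M_5$ vanishing on 𝕄 vanishes on Lie algebras. By Lemma 1 it is totally skew. But ⟨ξ₃,τ⟩ = ±⟨[τ,τ],ξ⟩ = 0.

(b) By Lemma 1, a constituent of $\mathcal H$ that vanishes on Lie algebras is [2,1⁴] or [1⁶]. It would give a nonzero skew identity of 𝕄 of degree five. By Lemma 2(a), all skew polynomials of degree five would then vanish on 𝕄. This is false: ⟨p(ξ,ξ,ξ;τ),v⟩ is a nonzero multiple of $\varphi\wedge\iota_v\varphi\neq0$, where φ = ⟨[·,·],·⟩ is the G₂ three-form.

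So the restriction of $\mathcal H$ to S₅ embeds in the space of Lie identities of $\mathfrak{sl}_2$ inside

$$\mathrm{Lie}(5)=[4,1]+[3,2]+[2,2,1]+[3,1,1]+[2,1^3].$$

The first three constituents are not identities. Indeed, s(x,x;x,[x,y]), p(x,y,[x,y];x) and p(x,y,z;[x,y]) are nonzero highest weight functions on $\mathfrak{sl}_2$. By the branching rule, $\mathcal H$ is zero or [3,1³].

The polynomial [x,s(a,c;b,d)] − s(a,c;x,[b,d]) vanishes on 𝕄. At c = w ∈ W and x,a,b,d ∈ V it equals ⅓ x∧a∧b∧d∧w. Hence $\mathcal H\cong[3,1^3]$.

By Pieri's rule, the forms in $\mathcal H$ skew in four given variables make up a line, and they are symmetric in the other two variables. Let h span this line. The evaluation just made gives (6). Skew-symmetrization in five variables kills [3,1³].

(c) By (a), ⟨p(x,y,z;u),v⟩ is symmetric in u,v. So it suffices to show that ⟨p(x,y,J(x,y,z);u),u⟩ = 0. This expression is linear in z, so it equals ⟨f(x,y,u),z⟩ for some polynomial f. It vanishes on Lie algebras. It vanishes on 𝕄 because J(x,y,z) is orthogonal to [x,y]. Kornev's theorem gives f = 0. ∎

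## 3. Alternative envelopes

Let $L_a,R_a$ be left and right multiplication by a ∈ M in U = U(M). Operators now act on the left. Put

$$\rho_a=L_a-R_a,\qquad T_a=L_a+R_a,\qquad \delta(a,b)=[L_a,R_b]=(a,b,\cdot\,).$$

The defining relations of U show that δ is skew, $[L_a,L_b]=L_{[a,b]}-2\delta(a,b)$, and $[R_a,R_b]=-R_{[a,b]}-2\delta(a,b)$. Thus

$$[\rho_a,\rho_b]=\rho_{[a,b]}-6\delta(a,b),\quad [T_a,T_b]=\rho_{[a,b]}-2\delta(a,b),\quad[\rho_a,T_b]=T_{[a,b]}.\tag{7}$$

On M we have δ(a,b) = ⅙J(a,b,·) and $[T_a,T_b]=\{a,b,\cdot\}$.

Let $\mathfrak k$ be the Lie algebra generated by the $\rho_a$, and put $\mathfrak l=\mathfrak k\oplus T_M$. Every $D\in\mathfrak k$ kills 1 and satisfies $[D,T_a]=T_{Da}$. So the symmetrization map

$$\sigma:S(M)\to U,\qquad c^n\mapsto T_c^n1,$$

is $\mathfrak k$-equivariant. It is bijective by [PS].

The relation $L_{cu}=T_cL_u-L_uR_c$ and its mirror image give $L_{c^n}=L_c^n$ and $R_{c^n}=R_c^n$. Since the powers $c^n$ span U, its ideals are exactly its $\mathfrak l$-submodules.

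Let $\mathfrak a$ be the ideal generated by all $T_{[x,y]}J(x,y,z)$ with x,y,z ∈ M.

**Lemma 4.** *The algebra $A=U/\mathfrak a$ is alternative.*

*Proof.* **Step 1.** We show that on A

$$\rho_x\delta(x,y)+\delta(x,y)\rho_x=0.\tag{8}$$

By (1), this operator kills M. It therefore sends $\sigma(c^n)$ to a multiple of $\sigma(c^{n-2}uv)$, where u = [x,c] and v = J(x,y,c).

Put $u_i=\rho_c^{2i}u$ and $v_j=\rho_c^{2j}v$. By (7), $[T_c,[T_c,T_a]]=T_{\rho_c^2a}$. In each word of $\sigma(c^{n-2}uv)$, move all factors $T_c$ to the left. We obtain a combination of powers of $T_c$ applied to the elements

$$T_{u_i}v_j=T_{v_j}u_i,\qquad\{c,u_i,v_j\},\qquad\{c,v_j,u_i\}.$$

The last two vanish by Kornev's theorem. Indeed, v = 0 in a Lie algebra. In 𝕄 the vectors c,u,v are pairwise orthogonal, and $u_i,v_j$ are multiples of u,v.

For the first element, put $x'=\rho_c^{2i}x$ and $y'=\rho_c^{2j}y$. Linearizing the generators of $\mathfrak a$ and using (1), we get

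$$T_{u_i}v_j=T_{[x',c]}J(x,y',c)\equiv-T_{[x,c]}J(x',y',c)=-T_{[x,c]}J(x,\rho_c^{2i}y',c)\equiv0\pmod{\mathfrak a}.$$

This proves (8).

**Step 2.** Fix a,b ∈ M, and put e = [a,b] and δ = δ(a,b). Since δ kills a, b and e, it commutes with $T_a,T_b,T_e$. By (8) it anticommutes with $\rho_a$ and $\rho_b$, hence with $T_e=[\rho_a,T_b]$. Therefore $T_e\delta=0$.

Commuting the middle relation of (7) with $\rho_b$ gives $\delta(e,b)=\frac12[\rho_b,\delta]=\rho_b\delta$. Also δ commutes with $\rho_e=[\rho_a,\rho_b]+6\delta$. Linearize (8) in x at a,e, with y = b. The result is

$$0=(2\rho_e+[\rho_a,\rho_b])\delta=3[T_a,T_b]\delta.$$

Thus $T_a$ commutes with $L_b$ and $R_b$ on δA, and this subspace is stable under all three operators. Since $\delta L_b=R_b\delta$, the operator

$$[R_a,L_b^m]=\sum_{i+j=m-1}L_b^iR_b^j\,\delta$$

commutes with $T_a$. So does $[L_a,R_b^m]$, by the same argument. As the powers $b^m$ span A, for all u,v ∈ A we have

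$$T_a(a,u,v)=(a,T_au,v)=(a,u,T_av).\tag{9}$$

**Step 3.** Let $L_a,R_a$ act on bilinear maps A×A → A through the output, the first input and the second input. Call these six commuting operators $l_i,r_i$, for i = 0,1,2 respectively. Work modulo the ideal of polynomials in them that kill the multiplication of A.

The relations of U say that

$$l_1-l_0=l_2-r_1=r_0-r_2=:d.$$

Then (9) says that $d\,l_0=d\,r_1=d\,r_2$. Since $(t+d)^n-t^n$ is divisible by d, it follows that

$$l_1^n-l_0^n=l_2^n-r_1^n=r_0^n-r_2^n.$$

That is, $(a^n,u,v)=-(u,a^n,v)=(u,v,a^n)$. The powers $a^n$ span A, so A is alternative. ∎

In the next criterion, θ(a,j) plays the role of multiplication by the scalar ⟨a,j⟩.

**Proposition 5.** *Suppose there is a bilinear map θ : M′×J(M) → Hom(M′,J(M)) with the following properties, for all a,b ∈ M′, j,j′ ∈ J(M) and x,y,z ∈ M.*

1. *θ(b,j)a − θ(a,j)b = {a,b,j}.*
2. *θ(a,j) commutes with $\rho_x$, and $\theta(\rho_xa,j)+\theta(a,\rho_xj)=0$.*
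3. *θ(a,ζb) = θ(b,ζa) for every value ζ of θ.*
4. *θ(j,j′) = θ(j′,j).*
5. *θ([x,y],J(x,y,z)) = 0.*

*Then M is special.*

*Proof.* By Lemma 4 it suffices to show that $M\cap\mathfrak a=0$. Write J = J(M), and let Z be the span of the values of θ.

Let $\mathfrak l'=\mathfrak k\oplus T_{M'}$ act on J⊕Z as follows. The algebra $\mathfrak k$ acts naturally on J and trivially on Z, and

$$T_aj=\theta(a,j),\qquad T_a\zeta=\zeta a.$$

Conditions 1–3 say that this is a representation. Let Π be the induced $\mathfrak l$-module. It contains J⊕Z, by the Poincaré–Birkhoff–Witt theorem for $\mathfrak l$.

Let I be the ideal of U generated by J. Consider the surjection $\mathrm{Ind}_{\mathfrak k}^{\mathfrak l}J\to I$. Its associated graded map into S(M) is the multiplication S(M)⊗J → S(M). By exactness of the Koszul complex, the kernel of that multiplication is generated by the elements j⊗j′ − j′⊗j. Their lifts $T_j\otimes j'-T_{j'}\otimes j$ map to zero in I. By induction on degree, these lifts generate the kernel of the surjection.

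By condition 4, the identity map of J therefore extends to an $\mathfrak l$-homomorphism I → Π. By condition 5, this homomorphism kills $\mathfrak a$. Hence $J\cap\mathfrak a=0$. Finally, $M\cap\mathfrak a\subset M\cap I=J$, because I maps to zero in U(M/J). ∎

By (4), the choice θ = 0 works for Γ. Thus **Γ is special**.

*Proof of Theorem C.* By (5) and the hypothesis,

$$s([a_1,a_2],j;b_1,b_2)=p(a_1,a_2,j;[b_1,b_2])\qquad(j\in J(M)).$$

So the formula θ(a,j)[b₁,b₂] = s(a,j;b₁,b₂) gives a well-defined map θ.

Write the necessary elements of M′ as brackets. Conditions 1 and 2 then become

$$\begin{gathered}
s([b_1,b_2],j;a_1,a_2)-s([a_1,a_2],j;b_1,b_2)=\{[a_1,a_2],[b_1,b_2],j\},\\
[x,s(a,j;b_1,b_2)]=s(a,j;x,[b_1,b_2]),\\
s([x,a],j;b_1,b_2)+s(a,[x,j];b_1,b_2)=0.
\end{gathered}$$

These are multilinear identities of 𝕄 of degree five with j as an argument, so they hold in M.

By Lemma 3(a), s is symmetric in its first two arguments. This gives condition 4. It also gives condition 3: since ζ commutes with every $\rho_x$ on M′, we have s(a,ζb;c₁,c₂) = ζs(a,b;c₁,c₂). Condition 5 is Lemma 3(c). ∎

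## 4. The form h with a Jacobian argument

For a form f put $(\rho_y\cdot f)(x_1,\dots,x_n)=\sum_if(\dots,\rho_yx_i,\dots)$.

**Lemma 6.**

(a) *$\rho_y\cdot h=0$.*

(b) *The submodule of $\mathcal M_7$ vanishing on 𝕄 contains none of [3,1⁴], [2,2,2,1], [3,2,2].*

*Proof.* (a) The form $\rho_y\cdot h$ vanishes on 𝕄 and on Lie algebras. By Pieri's rule, its constituents are among [4,1³], [3,2,1,1] and [3,1⁴]. Lemmas 1 and 2(b) exclude them all.

(b) The first diagram is excluded by Lemma 2(b). The other two contain [2,2,2] on restriction to S₆, and [2,2,2] does not occur in Lie(6) [Kl]. Such constituents therefore vanish on Lie algebras, and Lemma 1 applies. ∎

### Sign conventions

To remove signs, multiply each argument by its own odd Grassmann generator, and extend all operations by

$$f(\varepsilon_1x_1,\dots,\varepsilon_nx_n)=\varepsilon_1\cdots\varepsilon_nf(x_1,\dots,x_n).$$

For odd arguments put a⋆b = ε[a,b], where ε is a further odd generator. Then a⋆b and J(a,b,c) are odd, and are *symmetric* in their arguments. Common Grassmann factors will be dropped.

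This convention twists the action of $S_n$ by the sign character. Write (λ) for [λ]⊗sgn, whose *columns* have lengths λ. The diagrams excluded by Lemma 6(b) are

$$(5,1,1),\qquad(4,3),\qquad(3,3,1).\tag{10}$$

For six odd arguments, let $h_{ik}$ be the value of h with the arguments i,k in the first two places. By Lemma 3(b),

$$h_{ik}=-h_{ki},\qquad\sum_kh_{ik}=0.$$

Lemma 6(a) reads $\sum_ih(\dots,y\star x_i,\dots)=0$. Indices in any one entry of an array are always distinct.

A function on the r-subsets of a larger finite set is *additive* if it has the form $P\mapsto\sum_{m\in P}c_m$. The coefficients $c_m$ are then unique. Let $\Delta_a$ denote the difference obtained by replacing a with a new index a′. A function is additive exactly when all its second differences $\Delta_a\Delta_b$ vanish.

**Lemma 7.** *Let f(P,Q) be defined on pairs of disjoint subsets, of sizes r and s, of a set with at least r+s+3 elements. If f is additive in each argument, then $f(P,Q)=\sum_{m\in P,\,a\in Q}e(m,a)$ for a unique array e.*

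*Proof.* Write $f(P,Q)=\sum_{a\in Q}c_a(P)$. A second difference in P involves r+2 elements and leaves more than s others. By uniqueness of coefficients it kills each remaining $c_a$. So each $c_a$ is additive. ∎

### Eight arguments

**Proposition 8.**

(a) *If one of six arguments is j ∈ J(M), then there are values $\gamma_i$, indexed by the other five and unique up to a common constant, such that*

$$h_{ik}=\gamma_i-\gamma_k,\qquad h_{ji}=5\gamma_i-\sum_k\gamma_k.\tag{11}$$

(b) *For eight arguments there is a symmetric array B(m,i), unique up to a constant, such that for every triple P of them and j = J(P) one can take*

$$\gamma_i=\sum_{m\in P}B(m,i).\tag{12}$$

*Proof.* Distinguish one argument j. Under permutations of the other five, $\mathcal H=(4,1)+(3,1,1)$. The first summand is spanned by the $h_{ji}$. The second is spanned by the sums $h_{ik}+h_{kl}+h_{li}$ not involving j.

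Let ν be either summand. Substituting a bracket or a Jacobian for j gives maps

$$\nu\cdot(2)\to\mathcal M_7,\qquad\nu\cdot(3)\to\mathcal M_8,$$

where the dot denotes the induction product. The first map kills the constituents (10).

For $\eta\in\mathcal H$, Lemma 6(a) gives

$$\rho_y\cdot\big(\eta([a,b],\dots)\big)=\eta(J(y,a,b),\dots).$$

Hence the natural multiplication ν·(2)·(1) → ν·(3) takes the kernel of the first map into the kernel of the second.

We use Olver's refinement of Pieri's rule (see [SW]): in the Sym(E)-module $S_\nu E\otimes\mathrm{Sym}(E)$, the submodule generated by a constituent μ contains every constituent λ ⊃ μ. By Schur–Weyl duality, the second map kills every constituent that contains a diagram from (10) occurring in ν·(2).

For ν = (3,1,1), the constituents of ν·(3) are

$$(6,1,1),\ (5,2,1),\ (5,1,1,1),\ (4,3,1),\ (4,2,1,1),\ (3,3,1,1).$$

The first three contain (5,1,1). The last three are killed by Lemma 1. So all the sums $h_{ik}+h_{kl}+h_{li}$ vanish. Together with the zero row sums, this gives (a).

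For ν = (4,1), the constituents are

$$(7,1),\ (6,2),\ (5,3),\ (4,4),\ (6,1,1),\ (5,2,1),\ (4,3,1),$$

each occurring once. All but the first two contain (4,3) or (5,1,1). So the array of differences $\gamma_i-\gamma_k$, indexed also by P, has only the types (7,1) and (6,2).

Symmetric arrays B modulo constants have exactly these two types. The map from them to arrays of differences given by (12) is injective, by uniqueness of additive coefficients. This gives (b). ∎

### A Jacobian and a bracket

Fix j ∈ J(M) and a set I of six further arguments. There are two ways to merge a pair and apply (11).

- Merge a,b ∈ I into ∗ = a⋆b. Call the resulting values $\gamma^{ab}_i$, normalized by $\gamma^{ab}_*=0$.
- Merge y ∈ I with j into y⋆j, which again lies in J(M). Call the resulting values $\gamma^y_i$, normalized by $\sum_i\gamma^y_i=0$.

**Proposition 9.** *There are values $\beta_i$ and $c_y$, for i,y ∈ I, such that*

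$$\gamma^{ab}_i=\beta_a+\beta_b,\qquad\gamma^y_i=\beta_i+c_y.$$

*Proof.* **Step 1: four relations.** Lemma 6(a), applied with y ∈ I and then with y = j, gives

$$\gamma^y_i+\sum_{b\ne y,i}\gamma^{yb}_i\quad\text{is independent of }i,\tag{R1}$$

$$\sum_{y\ne i,k}(\gamma^y_i-\gamma^y_k)+5\gamma^i_k-5\gamma^k_i=0.\tag{R2}$$

For any pair ab of the seven arguments, write $h^{ab}_{ik}$ for the value of $h_{ik}$ after merging that pair.

The antisymmetric array $A_{ik}=\sum_{ab}h^{ab}_{ik}$, summed over pairs avoiding i and k, has no component (5,1,1). Hence $A_{ik}=A_{jk}-A_{ji}$. With all summation indices now in I, this says

$$\sum_{ab\not\ni i,k}(\gamma^{ab}_i-\gamma^{ab}_k)+\sum_{y\neq i,k}(\gamma^y_i-\gamma^y_k)=A_{jk}-A_{ji},\tag{R3}$$

where $A_{jk}=\sum_{ab\not\ni k}\big(5\gamma^{ab}_k-\sum_l\gamma^{ab}_l\big)$.

Next fix u ∈ I, and consider the function $S\mapsto\sum_{i\in S}h^{S\setminus i}_{ui}$ on triples of the other six arguments. It has no component (3,3), because (4,3) and (3,3,1) are excluded. So its third differences vanish. Write I = {u,z,a,a′,b,b′}, and take the third difference along (z,j), (a,a′), (b,b′). By (11),

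$$\Delta_a\Delta_b\Big(6\gamma^{ab}_u-\sum_l\gamma^{ab}_l-\gamma^{ab}_z-\gamma^{za}_b-\gamma^{zb}_a+\gamma^a_b+\gamma^b_a\Big)=0.\tag{R4}$$

**Step 2: solving the relations.** The system is linear and S₆-invariant, so we treat each isotypic component separately. By (R1), the $\gamma^{ab}_i$ determine the $\gamma^y_i$. By Young's rule, arrays $\gamma^{ab}_i$ have the types

$$(6)+2(5,1)+2(4,2)+(4,1,1)+(3,3)+(3,2,1).$$

*Types (3,2,1) and (3,3).* Arrays with two indices have no such components, so $\gamma^y_i=0$ and $\sum_l\gamma^{ab}_l=0$.

In type (3,2,1), the symmetrization $\gamma^{ab}_z+\gamma^{za}_b+\gamma^{zb}_a$ also vanishes, and (R4) gives $\Delta_a\Delta_b\gamma^{ab}_u=0$. In type (3,3), the array is totally symmetric, and (R4) gives $\Delta_a\Delta_b(6\gamma^{ab}_u-3\gamma^{ab}_z)=0$. Exchanging u and z gives $\Delta_a\Delta_b\gamma^{ab}_u=0$ again.

In both cases $\gamma^{ab}_u=f(a,u)+f(b,u)$ comes from an array with two indices, so it is zero.

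*Type (4,1,1).* Here $\gamma^{ab}_i=f_{ai}+f_{bi}$, where f is antisymmetric with zero row sums. Relation (R1) gives $\gamma^y_i=-3f_{yi}$. Then (R2) gives $-36f_{ik}=0$.

*Type (4,2).* Here $\gamma^{ab}_i=C'_{ab}+C_{ai}+C_{bi}$, where C and C′ are symmetric with zero row sums. Relation (R1) gives $\gamma^y_i=C'_{yi}-3C_{yi}$. Then (R4) gives $\Delta_a\Delta_b(3C'_{ab}-6C_{ab})=0$, so C′ = 2C.

*Type (5,1).* Here $\gamma^{ab}_i=\beta_a+\beta_b+\mu_i$ with $\sum\beta_i=\sum\mu_i=0$. Relation (R1) gives $\gamma^y_i=\beta_i-4\mu_i+c_y$. We have $A_{jk}=46\mu_k-4\beta_k$, so (R3) becomes

$$4(\beta_i-\beta_k)-10(\mu_i-\mu_k)=4(\beta_i-\beta_k)-46(\mu_i-\mu_k).$$

Thus μ = 0.

Absorbing type (6) into β, we obtain

$$\gamma^{ab}_i=\beta_a+\beta_b+2C_{ab}+C_{ai}+C_{bi},\qquad\gamma^y_i=\beta_i-C_{yi}+c_y.\tag{13}$$

**Step 3: C = 0.** By linearity, we may assume that j is a Jacobian. Take nine arguments and let j = J(P), where P varies over their triples. Add a superscript P to γ, β and C.

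Let $B^{ab}$ be the array of Proposition 8(b) after merging a and b. By (12) and (2),

$$\gamma^{P;ab}_i=\sum_{m\in P}\big(B^{ab}(m,i)-B^{ab}(m,*)\big),\tag{14}$$

$$\gamma^{P;y}_i=\frac12\sum_{ab\subset P}\big(B^{ab}(*,i)+B^{ab}(r,i)+B^{ab}(y,i)\big)+\mathrm{const}(P,y).\tag{15}$$

In (15), r denotes the third element of P.

Fix two indices i,i′. For disjoint pairs ab, cd among the other seven, let P be the remaining triple, and put

$$D(ab;cd)=\gamma^{P;ab}_i-\gamma^{P;ab}_{i'}.$$

By (14), D is additive in cd. By (13) and the zero row sums of $C^P$, we have D(ab;cd) = −D(cd;ab). Lemma 7 gives

$$D(ab;cd)=\sum_{m\in ab,\ l\in cd}K(m,l;i,i'),$$

where K is antisymmetric in its first two indices and in its last two.

Fix two more indices y,y′. For each of the five remaining indices a put

$$u_a=K(a,y';i,i')-K(a,y;i,i').$$

By (14), for any further index c,

$$\Delta_y\Delta_iB^{ab}(y,i)=D(ab;y'c)-D(ab;yc)=u_a+u_b.\tag{16}$$

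Since $B^{ab}$ is symmetric, $u_a$ is unchanged by the exchange (y,y′) ↔ (i,i′).

Split the five remaining indices as P ∪ {b,b′}. The first formula of (13) gives

$$\Delta_y\Delta_iC^P_{yi}=D(yb;y'b')-D(y'b;yb')=2K(y,y';i,i')+u_b+u_{b'}.$$

The second formula of (13), with (15) and (16), gives $-\Delta_y\Delta_iC^P_{yi}=\sum_{a\in P}u_a$. Adding these two equations, we get

$$2K(y,y';i,i')=-\sum_au_a,\tag{17}$$

where the sum has five terms. So K is also unchanged by the exchange. Now consider

$$K(y,y';i,i')-u_a=K(a,y;i,i')+K(y,y';i,i')+K(y',a;i,i').$$

This array is antisymmetric in a,y,y′ and unchanged by the exchange. It is therefore antisymmetric in all five indices.

By (16) and (17), it is obtained linearly and equivariantly from the array $B^{ab}(m,i)$ with m,i ≠ ∗. That array lies in the permutation module of shape (5,2,2), whose constituents are indexed by partitions with at most three parts. No such constituent admits antisymmetry in five indices.

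Hence $u_a=K(y,y';i,i')$ for every a, and (17) gives K = 0. Thus all second differences of $C^P$ vanish. Since its row sums are zero, $C^P=0$. ∎

## 5. The obstruction in all degrees

Let $\mathcal G_n\subset\mathcal M_n$ be spanned by the forms

$$\eta(J(m_1,m_2,m_3),m_4,\dots,m_8),$$

where $\eta\in\mathcal H$ and the $m_i$ are monomials. It is zero for n < 8.

**Proposition 10.** *No nonzero element of $\mathcal G_n$ vanishes on Γ. Every constituent of $\mathcal G_n$ has a first column of length at least n−2.*

*Proof.* **Step 1: a pairing.** For j ∈ J(M) and u ∈ M′ put

$$\pi(j,u;x)=h(j,u;x_1,\dots,x_4).$$

By Proposition 9, the values γ at x₁,…,x₄ coincide. So every form in $\mathcal H$, evaluated on these six arguments, is a fixed multiple of π. In the odd convention,

$$\pi(j,u;x)=4(\gamma_u-\gamma_{x_i}),\qquad\pi(j,a\star b;x)=-4(\beta_a+\beta_b).\tag{18}$$

For ordinary arguments, π has three properties.

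(i) *It vanishes if some $x_i\in M'$.* In that case all five values γ coincide.

(ii) *$\pi(\rho_yj,u;x)=-\pi(j,\rho_yu;x)$.* This follows from Lemma 6(a) and (i).

(iii) *For u ∈ M′, π(j,[u,y];x) is skew in y,x₁,…,x₄. In particular it vanishes for y ∈ M′.* To see this, apply (18) to I = {u,y,x₁,…,x₄}. By (i), $\beta_a+\beta_b=0$ whenever a,b ≠ u. So $\beta_a=0$ for a ≠ u, and $\pi(j,u\star y;x)=-4\beta_u$ does not depend on the choice of y in I∖{u}.

**Step 2: a spanning set for n ≥ 9.** If one of m₄,…,m₈ is a product, the corresponding generator of $\mathcal G_n$ is a multiple of a value of π. Otherwise its Jacobian has degree at least four, and is a sum of terms [y,j′] with j′ in the Jacobian ideal. By Proposition 9 and (18), the generator is again a combination of values of π.

The Jacobian ideal is generated by Jacobians of variables. By (i)–(iii), $\mathcal G_n$ is therefore spanned by the forms

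$$\pi\big(J(p_1,p_2,p_3),\ \rho_{y_{n-9}}\cdots\rho_{y_1}[a,b];\ x_1,\dots,x_4\big),$$

in which all letters are variables. By (ii) and (iii), such a form is skew in all the y's and x's together. After multiplication by the sign of the order in which its variables are written, it depends only on the sets P = {p₁,p₂,p₃} and ab. Call it g(P;ab).

The function g is additive in ab. To see this, move the operators $\rho_y$ onto the Jacobian by (ii), and use the second formula of (18).

It is also additive in P, by (12) and the first formula of (18). Indeed, a second difference in P can be taken using only two of the four x's, so a third can serve as the fixed $x_i$.

By Lemma 7, there are unique forms $e(m,a)\in\mathcal G_n$ such that

$$g(P;ab)=\sum_{m\in P}\big(e(m,a)+e(m,b)\big).\tag{19}$$

They span $\mathcal G_n$, and $S_n$ permutes them up to the sign character.

**Step 3: e(a,m) = ±e(m,a).** First let n ≥ 10, and let P and Q be disjoint triples. Then

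$$2\sum_{m\in P,\,a\in Q}e(m,a)=\sum_{ab\subset Q}g(P;ab)$$

is, up to the sign normalization, $\pi(J(P),\rho_{y_{n-9}}\cdots\rho_{y_2}J(Q);x)$. Now use (ii), the symmetry of h, and the skew-symmetry in the y's. They show that exchanging P and Q multiplies this expression by a sign depending only on n. Uniqueness in Lemma 7 proves the claim.

Now let n = 9. By (18), we may rescale e so that $\beta^P_a=\sum_{m\in P}e(m,a)$. By Proposition 9 and (14), $B^{ab}(m,i)$ is constant for m,i ≠ ∗. Normalize this constant to zero. Then (14) gives

$$B^{ab}(m,*)=-e(m,a)-e(m,b).$$

Substitute this in (15) and use $\gamma^{P;y}_i=\beta^P_i+c_y$. We find that $\sum_{m\in P}(e(m,i)+e(i,m))$ is independent of i ∉ P. So e(m,i) + e(i,m) is independent of both indices.

Summing (19) over all P and ab shows that this common value is a multiple of h(ξ₃,τ;ξ,ξ,ξ,ξ). That form is zero by Lemma 2(a).

Thus, for every n ≥ 9, the forms e(m,a) with m < a span $\mathcal G_n$.

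**Step 4: evaluation on Γ.** Fix s ≠ t. Substitute 1 ∈ W for the variable s, and independent vectors of V for all variables other than s and t. For t substitute a functional in W\* that is nonzero on the product of those vectors. Call this evaluation $\mathrm{ev}_{st}$.

Since [V,V] = 0, the value of g(P;ab) is zero unless one of s,t lies in P and the other in ab. In each of those two cases the value is nonzero, by (6) and the formula J(w,v₁,v₂) = −2v₁∧v₂∧w. Within each case it is independent of P and ab, by skew-symmetry in the vectors of V.

By uniqueness in (19), $\mathrm{ev}_{st}\,e(m,a)\neq0$ exactly when {m,a} = {s,t}. So the forms e(m,a) with m < a are linearly independent on Γ.

For n = 8, Proposition 8 shows that $\mathcal G_8$ consists of the combinations $\sum_{m<i}\lambda_{mi}B(m,i)$ with $\sum\lambda_{mi}=0$. Under $\mathrm{ev}_{st}$, the differences $\gamma_i-\gamma_k$ vanish unless exactly one of s,t lies in P. If s ∈ P and t ∉ P, the four values γ at vectors of V coincide. By (6), $\gamma_t$ differs from them by a nonzero constant c independent of P. The same holds with s and t exchanged.

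By (12), $\mathrm{ev}_{st}B$ is therefore constant on all pairs except {s,t}, where it differs by c. The combination above evaluates to $c\lambda_{st}$. This proves the first assertion for all n.

Finally, $\mathcal G_8$ has only the types (7,1) and (6,2). For n ≥ 9, $\mathcal G_n$ is a quotient of the sign twist of the permutation module on ordered pairs. This gives the second assertion. ∎

### Proofs of Theorems A and B

Let F be the free Malcev algebra of countable rank. Take the multilinear identities of degree five of 𝕄, substitute a Jacobian for one argument, and let G be the T-ideal of F that they generate. By Theorem C, F/G is special.

If f ∈ G is multilinear of degree n−1, then $\langle f,x_n\rangle\in\mathcal G_n$, because outer multiplications can be moved onto $x_n$.

*Proof of Theorem A.* Let f ∈ F vanish on all special Malcev algebras. In characteristic zero we may assume that f is multilinear, of degree n−1. Since F/G is special, f ∈ G. Since Γ is special, the form $\langle f,x_n\rangle\in\mathcal G_n$ vanishes on Γ. By Proposition 10, f = 0.

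Hence, in any rank, the canonical map from the free Malcev algebra to the free alternative algebra is injective. ∎

*Proof of Theorem B.* By Proposition 10, every constituent of $\mathcal G_n$ has at least six rows. By the branching rule, every constituent of a multilinear component of G has at least five rows. The corresponding Schur functors vanish on a four-dimensional space.

So the identities G hold in the free Malcev algebra of rank four, and hence in all its quotients. Theorem C applies to each of them. ∎

## References

[BFSS] A. Buchnev, V. Filippov, I. Shestakov, S. Sverchkov, result announced in the talk *Speciality problem for Malcev algebras*, Fields Institute. Abstract at av.fields.utoronto.ca/talks/Speciality-problem-Malcev-algebras.

[F] V. T. Filippov, Imbedding of Mal'tsev algebras in alternative algebras, *Algebra i Logika* 22 (1983), 443–465.

[K] A. I. Kornev, Free Malcev algebra of rank three, arXiv:1103.6011.

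[Kl] A. A. Klyachko, Lie elements in the tensor algebra, *Siberian Math. J.* 15 (1974), 914–920.

[LS] V. H. López Solís, On a problem by Nathan Jacobson for Malcev algebras, arXiv:2106.01155.

[M] A. I. Malcev, Analytic loops, *Mat. Sbornik* 36 (1955), 569–576.

[P] S. V. Pchelintsev, Speciality of metabelian Mal'tsev algebras, *Math. Notes* 74 (2003), 245–254.

[PS] J. M. Pérez-Izquierdo, I. P. Shestakov, An envelope for Malcev algebras, *J. Algebra* 272 (2004), 379–393.

[Sa] A. A. Sagle, Malcev algebras, *Trans. Amer. Math. Soc.* 101 (1961), 426–458.

[Sh] I. P. Shestakov, Free Malcev superalgebra on one odd generator, *J. Algebra Appl.* 2 (2003), 451–461.

[Sv] S. R. Sverchkov, Varieties of special algebras, *Comm. Algebra* 16 (1988), 1877–1919.

[SW] S. V. Sam, J. Weyman, Pieri resolutions for classical groups, *J. Algebra* 329 (2011), 222–259.

[SZ] I. P. Shestakov, N. Zhukavets, Speciality of Malcev superalgebras on one odd generator, *J. Algebra* 301 (2006), 587–600.
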